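\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\np}{\textsf{NP}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{$N^{\Omega(1)}$ Hardness for Hypergraph Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
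\maketitle

\begin{abstract}
We prove that for some constants $r$ and $\eps>0$ it is \np-hard to color a $2$-colorable $r$-uniform hypergraph on $N$ vertices with $N^{\eps}$ colors, or even to find an independent set of size $N^{1-\eps}$. Up to the value of the exponent, this is optimal. The largest earlier bound for constant uniformity was Huang's $2^{(\log N)^{1/10-o(1)}}$, which builds on work of Khot and Saket and uses a quasi-polynomial reduction. Assuming only $\textsf{P}\ne\np$, the known bound was polylogarithmic.

The main component is a substitute for the Long Code that has polynomial size and can be decoded from subsets of polynomially small density. We obtain it from local tests in the rank metric. A multilinear bundling step then lets us start from a PCP whose error is only inverse polylogarithmic.
\end{abstract}

\section{Introduction}

An $r$-uniform hypergraph $H$ is a family of $r$-element subsets, called edges, of a set of $N$ vertices. A set of vertices is \emph{independent} if it contains no edge, and $H$ is \emph{$q$-colorable} if $q$ independent sets cover the vertices. Write $\alpha(H)$ for the largest density of an independent set. Every coloring uses at least $1/\alpha(H)$ colors.

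For graphs, $2$-coloring is easy. Coloring $3$-colorable graphs with any constant number of colors was only recently shown to be \np-hard \cite{FMW,OAI}. For $r\ge3$ the problem is already difficult for $2$-colorable inputs. The known polynomial-time algorithms use polynomially many colors, for example $\tilde O(N^{1-1/r})$ in general \cite{AKMR,CF} and $\tilde O(N^{1/5})$ for $r=3$ \cite{KNS}. The basic question is whether a polynomial number is necessary.

Guruswami, H{\aa}stad and Sudan \cite{GHS} ruled out a constant number of colors for $r=4$, and Dinur, Regev and Smyth \cite{DRS} did so for $r=3$. Most later progress used quasi-polynomial reductions. Saket \cite{Sak} reached $(\log N)^{\Omega(1)}$ colors for $r=4$, and Bhangale, KM and Rubin-Toles \cite{BKR} recently did the same for $r=3$. Guruswami, Harsha, H{\aa}stad, Srinivasan and Varma \cite{GHHSV} reached $2^{2^{\Omega(\sqrt{\log\log N})}}$ for $r=8$. Khot and Saket \cite{KS} obtained $2^{(\log N)^{\Omega(1)}}$ for $r=12$, Varma \cite{Var} lowered the uniformity to $8$, and Huang \cite{Hua} raised the bound to $2^{(\log N)^{1/10-o(1)}}$. Under polynomial reductions, the best bound is Bhangale's $(\log N)^{\Omega(1)}$ \cite{Bha}.

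We answer the question for a large constant uniformity.

\begin{theorem}\label{thm:main}
There are constants $r$ and $\eps>0$ such that, given an $r$-uniform hypergraph $H$ on $N$ vertices, it is \np-hard to distinguish the case that $H$ is $2$-colorable from the case that $\alpha(H)<N^{-\eps}$. In particular, it is \np-hard to color a $2$-colorable $r$-uniform hypergraph with $N^{\eps}$ colors.
\end{theorem}

With more colors in the promise, the exponent approaches $1$.

\begin{corollary}\label{cor:main}
Let $r$ be as above. For every $\gamma>0$ there is a constant $q$ such that coloring a $q$-colorable $r$-uniform hypergraph with $N^{1-\gamma}$ colors is \np-hard under randomized reductions.
\end{corollary}

Our $r$ is very large. The theorem therefore does not replace the earlier results for $r=3,4,8$, where polynomial hardness remains open.

\subsection{Proof Overview}

Let $n$ be the size of a \textsc{3-Sat} instance and let $k=\lceil\log n\rceil$. Our vertices are $2^{O(k)}$ vectors over $\F_2$, and a satisfying assignment colors them by a linear functional. This functional vanishes on every sum of an even number of vertices of one color. For an unsatisfiable instance, we must find in any $2^{-\beta k}$ fraction of the vertices a constant number of short even sums that cannot all vanish. There are two obstacles.

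The first is the size of the code. A set of density $2^{-\beta k}$ can be consistent with $\beta k$ labels, so we need alphabets $\Sigma$ of size $k^{O(1)}$. The Long Code $\F_2^\Sigma$ is then too long. Theorem~\ref{thm:code} replaces it by $2^{O(k)}$ subspaces of dimension $O(k)$. Short sums from a set that is dense in most of these subspaces imitate a dense subset of the whole Long Code.

That theorem rests on a linear proof system for messages of $k^{O(1)}$ bits, with $O(1)$ queries, questions and answers of $O(k)$ bits, and error $2^{-\Omega(k)}$ (Section~\ref{sec:pcp}). The proof consists of matrices, queried by matrix-vector products. By the polynomial Freiman--Ruzsa theorem we can check identities between them, but only up to errors of small rank. Over a growing field $\F$, polynomials in two variables with $ZY=\omega YZ$ allow us to remove such errors.

It remains to test that an additive map is close to an $\F$-linear one. Commuting with a few scalars is not enough, since errors accumulate along products. In Section~\ref{sec:lin} we encode the map in a rank-metric expander code whose checks commute with the scalars. Every commutator then has either very small or very large rank, and errors cannot accumulate.

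The second obstacle is that an independent set may miss almost all of the subspaces. The usual remedy would be a constant-query PCP with polynomially small error, which is the Sliding Scale Conjecture \cite{BGLR}. Instead, Section~\ref{sec:bundle} makes each vertex a sum of vectors from $k$ subspaces, in such a way that $O(1)$ differences isolate any one of them.

\section{Preliminaries}

Throughout, $k$ is a sufficiently large parameter and all constructions take time $2^{O(k)}$. The letter $\gamma$ denotes a small positive constant that may change between statements. We write $[w]=\{0,\dots,w-1\}$. Fourier coefficients and convolutions on an $\F_2$-space are defined by expectations.

\subsection{PCPs and Local Tests}

We start from the PCPs of Raz and Safra \cite{RS} and Arora and Sudan \cite{AS}; see also \cite{DFKRS,DHK}.

\begin{theorem}\label{thm:pcp}
There is a constant $c$ and a polynomial-time reduction from \textsc{3-Sat} instances of size $n$ to constraint systems of arity $c$ over an alphabet of size $(\log n)^{O(1)}$ with the following properties. Satisfiable instances give satisfiable systems. For unsatisfiable instances, no assignment satisfies more than a $(\log n)^{-c-1}$ fraction of the constraints.
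\end{theorem}

We may assume that each constraint has $c$ distinct variables and at least one satisfying tuple. We also use the line-point test \cite{AS,HKSS}.

\begin{theorem}\label{thm:ldt}
There is a constant $C$ such that the following holds over every finite field $\K$. Let $f:\K^m\to\K$, and give each line a polynomial of degree at most $D$. Suppose that these agree with $f$ at a random point of a random line with probability $\tau\ge C(D/|\K|)^{1/C}$. Then $f$ agrees with a polynomial of total degree at most $D$ on at least a $\tau^C/C$ fraction of $\K^m$.
\end{theorem}

The next statement is a standard form of the theorem of Gowers, Green, Manners and Tao \cite{GGMT}.

\begin{theorem}\label{thm:pfr}
Let $F$ be a partial map from $\F_2^K$ to $\F_2^K$ whose graph has at least $\delta2^{3K}$ additive quadruples, where $\delta\le1/2$. Then $F$ agrees with an affine map on $\delta^{O(1)}2^K$ points.
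\end{theorem}

Indeed, the Balog--Szemer\'edi--Gowers theorem and \cite{GGMT} give an affine subspace of size at most $2^K$ containing $\delta^{O(1)}2^K$ points of the graph. These points have distinct first coordinates, so the subspace is covered by $\delta^{-O(1)}$ graphs of affine maps.

\subsection{Pseudorandomness and Expansion}

\begin{lemma}\label{lem:prg}
For all constant integers $b,e$ there is a polynomial map $\F_2^{O(k)}\to\F_2^{k^b}$ of constant degree whose output fools all polynomials of degree $e$ with error $2^{-\Omega(k)}$.
\end{lemma}
\begin{proof}
Choose $s_0,\dots,s_{b+1}\in\F_{2^k}$ and output the bits $\Tr(s_0\prod_{j\ge1}s_j^{2^{i_j}})$ for all $0\le i_j<k/2$. This map is multilinear over $\F_2$, and by the Schwartz--Zippel lemma its bias is $O(2^{-k/2})$. By Viola's theorem \cite{Vio}, the sum of $e$ independent copies of a generator with bias $\delta$ fools degree $e$ with error $O(\delta^{1/2^{e-1}})$.
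\end{proof}

Finally we need the restricted spectral gap behind the monotone expanders of Bourgain and Yehudayoff \cite{BY}. This formulation is a special case of \cite[Corollary~C]{BIS}.

\begin{theorem}\label{thm:gap}
Let $\pi$ be the quasi-regular unitary representation of $\mathrm{SL}_2(\mathbb R)$ on $L^2(\mathbb P^1(\mathbb R))$. Every neighborhood of the identity contains a finite symmetric multiset $S$ of rational matrices such that $\E_{g\in S}\pi(g)$ has norm at most $1/2$ on the orthogonal complement of a finite-dimensional subspace.
\end{theorem}

\section{Testing Linearity over a Large Field}\label{sec:lin}

\begin{definition}
A \emph{system} consists of $O(1)$ equations $\sum_jA_jM_{i_j}B_j=0$, each with $O(1)$ terms, in $O(1)$ unknown matrices $M_i$. All matrices are over $\F_2$ and have $O(k)$ rows and columns. A \emph{$\rho$-solution} is an assignment under which every left-hand side has rank at most $\rho$.
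\end{definition}

Let $q$ be a constant power of $2$, to be fixed in Lemma~\ref{lem:design}. Put $w=q^b-1$ and $a=5b$, where $b$ is least such that $aw\ge k$. Then $aw=\Theta(k)$. Let $T\in\F_q[x]$ be monic and irreducible of degree $a$, and let $\F=\F_q[x]/(T)$.

\begin{theorem}\label{thm:lin}
There is a system, one of whose unknowns is an additive map $X:\F^w\to\F^w$, with the following properties.
\begin{itemize}
\item Every $\F$-linear $X$ extends to an exact solution that depends $\F_2$-linearly on $X$.
\item In every $\rho$-solution with $\rho\le\gamma k$, the map $X$ is within rank $O(\rho)$ of an $\F$-linear map.
\end{itemize}
\end{theorem}

It suffices to control the commutators $[\lambda,X]=\lambda X-X\lambda$ for \emph{all} scalars $\lambda$. This is a statement about almost invariant subspaces; compare \cite{KP}.

\begin{lemma}\label{lem:stab}
Let $M$ be an additive map between finite vector spaces over a field of characteristic $2$. If $[\lambda,M]$ has $\F_2$-rank at most $\rho$ for every scalar $\lambda$, then $M$ is within $\F_2$-rank $4\rho$ of a linear map.
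\end{lemma}
\begin{proof}
For $\F_2$-subspaces put $d(H,H')=2\dim(H+H')-\dim H-\dim H'$. Let $\Gamma$ be the graph of $M$. The function $H\mapsto\E_{\lambda\ne0}d(H,\lambda\Gamma)$ is submodular, so it has a unique largest minimizer $H$. By symmetry $H$ is invariant under scalars. The function is at most $2\rho$ at $\Gamma$, hence $d(H,\Gamma)\le2\rho$.

The vectors of $H$ with first component zero form a subspace that meets $\Gamma$ trivially, so its $\F_2$-dimension is at most $2\rho$. A scalar-invariant complement in $H$ is the graph of a partial linear map. It meets $\Gamma$ in a subspace of codimension at most $4\rho$ in $\Gamma$. Extend this map linearly.
\end{proof}

\subsection{Twisted Monotone Maps}

Call $\Psi:[w]\times\Z_a\to[36w]\times\Z_a$ \emph{twisted monotone} if it has the form $\Psi(i,z)=(\psi(i),z+s(i))$ with $\psi$ strictly increasing.

\begin{lemma}\label{lem:twist}
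For every $\nu>0$ there are $D$ and $\alpha>0$ such that, for all $w\ge a\ge2$, one can construct twisted monotone maps $\Psi_d$, $d\in[D]$, with
\[
\sum_{u\in[w]\times\Z_a}\Big(\E_d 1_S(\Psi_d(u))\Big)^2\le\nu^2|S|\qquad\text{whenever }|S|\le\alpha wa .
\]
\end{lemma}
\begin{proof}
Norms in this proof are $L^2$ norms for probability measures. We first find a constant $K$ and, for each $w\ge2$, constantly many strictly increasing maps $\psi_g:[w]\to[6w]$ such that $MF=\E_gF\circ\psi_g$ satisfies
\begin{equation}\label{eq:mix}
\|(MF-K\E F)_+\|\le\nu\|F\|\qquad\text{for all }F\ge0.
\end{equation}

Let $\Pi=\E_g\pi(g)$ be the $j$-th power of the operator in Theorem~\ref{thm:gap}. It is an operator of norm at most $2^{-j}$ plus one of finite rank. Approximate the latter by an operator whose kernel is bounded, say by $K_0$. Then $\|(\Pi F-K_0\int F)_+\|\le2^{1-j}\|F\|$ for $F\ge0$. Choose the neighborhood so small that every M\"obius map $g$ occurring in $\Pi$ sends $[0,1]$ into $[-1,2)$, with derivative in $[1/2,2]$. Put
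\[
\psi_g(i)=\lfloor2w(g(i/w)+1)\rfloor,\qquad\tilde F(y)=\sum_{l=0}^4F(\lfloor2w(y+1)\rfloor-l),
\]
where $F$ is zero outside $[6w]$. Each $\psi_g$ is strictly increasing. For $y\in[i/w,(i+1)/w)$ we have $F(\psi_g(i))\le\tilde F(g(y))$, so $MF(i)\le C\,\Pi\tilde F(y)$. Also $\|\tilde F\|\le C\|F\|$ and $\int\tilde F\le C\E F$. The constant $C$ is absolute, so a large $j$ gives (\ref{eq:mix}). By injectivity, $\|M\|\le\sqrt6$.

Now compose two such maps with a twist in between, as in the zig-zag product \cite{RVW}. With $\psi'_{g'}:[6w]\to[36w]$, define
\[
\Psi_{g,g'}(i,z)=\big(\psi'_{g'}(\psi_g(i)),\,z+\psi_g(i)\big).
\]
Let $S$ have density $\tau$, and density $\tau_z$ in $[36w]\times\{z\}$. Put $F(i,z)=\E_{g'}1_S(\psi'_{g'}(i),z+i)$. By (\ref{eq:mix}), $F=F'+F''$ with both parts nonnegative, $\|F'\|\le\nu\sqrt\tau$ and $F''(i,z)\le K\tau_{z+i}$. Hence $\E_iF''(i,z)\le2K\tau$ for every $z$. Moreover $\|F''\|\le\|F\|\le\sqrt{6\tau}$. Applying (\ref{eq:mix}) again for each $z$ gives
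\[
\|MF\|\le2\nu\sqrt{6\tau}+2K^2\tau\le6\nu\sqrt\tau
\]
for small $\tau$. The sum in the lemma equals $wa\|MF\|^2\le\nu^2|S|$.
\end{proof}

\subsection{A Subspace Design that Commutes with Scalars}

Let $\LL=\F_q(x)$ and $\LL_0=\F_q(T)$. The extension $\LL/\LL_0$ has basis $1,\dots,x^{a-1}$, and setting $T=0$ turns it into $\F/\F_q$. We pass to $\LL$ because its elements have degrees.

The \emph{pivot} of a nonzero vector $v$ over $\LL$ is $(i,\deg v_i\bmod a)$, where $i$ is its last nonzero coordinate. An $\LL_0$-subspace of dimension $e$ has exactly $e$ pivots. To see this, note that degrees in $\LL_0$ are multiples of $a$, so vectors with distinct pivots are independent. Conversely, the vectors $x^ze_i$ for which $(i,z)$ is not a pivot of the subspace span a space that meets it trivially.

The next proof combines the leading-term argument of Dvir and Shpilka \cite{DS} with the folded Wronskian of Guruswami and Kopparty \cite{GK}. The point is that the maps are $\LL$-linear while the subspaces need only be $\LL_0$-linear.

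\begin{lemma}\label{lem:design}
There are constants $q,\Delta,L,\theta,\alpha$, with $\Delta\ge2$ and $L\theta^2\le1/30$, such that the following holds for $W=\Delta w$. There are $\theta W\times W$ matrices $P_1,\dots,P_L$ over $\F_q[x]$, with entries of degree less than $a$, such that
\[
\E_l\dim P_lE\ge\tfrac34\dim E
\]
for every $\LL_0$-subspace $E\subseteq\LL^W$ of dimension at most $\alpha wa$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:twist} with $\nu^2=10^{-11}$. By repeating maps, assume that $10^8$ divides $D$. Let $\Delta=D^{10}$ and $h=10^{-8}\Delta$, and identify $d\in[\Delta]$ with $(d_1,\dots,d_{10})\in[D]^{10}$. Choose $q>20\Delta$ and a generator $\zeta$ of $\F_q^*$.

Regard a twisted monotone map as the $\LL$-linear map $e_i\mapsto x^{s(i)}e_{\psi(i)}$, with $0\le s(i)<a$. On pivots it acts as the original map. For $v=(v_d)_{d\in[\Delta]}$ with $v_d\in\LL^w$, define
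\[
f_{j,v}(Y)=\sum_d\Psi_{d_j}(v_d)Y^d,\qquad P_{j,l}v=\big(f_{j,v}(\zeta^{2hl+u})\big)_{u\in[2h]},
\]
for $1\le j\le10$ and $l\in[10^9]$. Thus $L=10^{10}$ and $\theta=72\cdot10^{-8}$.

Order the coordinates $(d,i)$ lexicographically and let $e=\dim E$. The \emph{$j$-position} of a pivot $(d,i,z)$ of $E$ is $\Psi_{d_j}(i,z)$. Let $S_j$ be the set of $j$-positions shared by more than $h$ pivots, so that $|S_j|\le e/h$. Call a pivot \emph{$j$-heavy} if its $j$-position is in $S_j$. For $j\ne j'$, Cauchy--Schwarz and Lemma~\ref{lem:twist} bound the number of pivots that are heavy for both by
\[
\sum_{d}\sum_{u\in[w]\times\Z_a}1_{S_j}(\Psi_{d_j}(u))\,1_{S_{j'}}(\Psi_{d_{j'}}(u))\le\Delta\nu^2e/h=e/1000.
\]
On average over $j$, therefore, at most $e/10+45e/1000<0.15e$ pivots are $j$-heavy.

Fix $j$. Choose one vector $v\in E$ for each pivot that is not $j$-heavy, and let $E'$ be their span, of dimension $e'$. Consider the matrix over $\LL_0[Y]$ with columns $(f_{j,v}(\zeta^uY))_{u\in[h]}$. If the pivot of $v$ lies in block $d_v$, the leading coefficient of its column is $(\zeta^{ud_v}c_v)_{u\in[h]}$. Here $c_v$ is a vector whose pivot is the $j$-position of the pivot of $v$.

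These leading coefficients are independent. Suppose that $\sum_v\zeta^{ud_v}\beta_vc_v=0$ for all $u\in[h]$, with $\beta_v\in\LL_0$ not all zero. Among the nonzero vectors $\beta_vc_v$, keep those with the largest last coordinate, and among these, those of largest degree in that coordinate. They share a $j$-position, so there are at most $h$ of them and their $d_v$ are distinct. Their top coefficients in $\F_q$ then contradict the nonvanishing of the Vandermonde determinant.

The matrix thus has a nonzero $e'\times e'$ minor, of degree at most $e'\Delta$. If $P_{j,l}$ has a kernel of dimension $\kappa_l$ on $E'$, the minor vanishes to order at least $\kappa_l$ at each of the points $\zeta^{2hl+u}$, $u\in[h]$. All these points are distinct. Hence $h\sum_l\kappa_l\le e'\Delta$, that is, $\E_l\kappa_l\le e'/10$. The lemma follows since $0.9\cdot0.85>3/4$.
\end{proof}

For an $\LL_0$-linear map $M$ on $\LL^W$ of rank at most $\alpha wa$, we obtain
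\begin{equation}\label{eq:confine}
\E_l\rank(P_lMP_l^\top)\ge\E_l\big(\rank(P_lM)+\rank(MP_l^\top)-\rank M\big)\ge\tfrac12\rank M.
\end{equation}
The first step is the Frobenius rank inequality. For the second, apply the lemma to the images of $M$ and of its adjoint under the form $\ell(u^\top v)$, where $\ell:\LL\to\LL_0$ is any nonzero $\LL_0$-linear map. Inequality (\ref{eq:confine}) is the rank analogue of the basic property of expander codes \cite{SS}.

\subsection{Proof of Theorem~\ref{thm:lin}}

\paragraph{The encoding.}
Consider $W\times W$ matrices $M$ over $\F_q[x]$ with entries of degree less than $a$. The conditions $P_lMP_l^\top=0$ are at most $3aL\theta^2W^2\le aW^2/10$ linear equations over $\F_q$. So the solutions, reduced modulo $T$, span an $\F$-space $\mathcal C$ of dimension at least $0.9W^2$. Every element of $\mathcal C$ lifts to a solution with entries of degree less than $2a$.

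We claim that $M\mapsto B^\top MB'$ maps $\mathcal C$ onto $\F^{w\times w}$ for suitable $B,B'\in\F^{W\times w}$. Let $B_0$ generate a Reed--Solomon code of length $W$ and dimension $w$. Take $B=\diag(\beta^i)B_0$ and $B'=\diag(\beta^{Wj})B_0$, with $\beta\in\F^*$. We need $BAB'^\top\notin\mathcal C^\perp$ for all $A\ne0$.

Give entry $(i,j)$ the weight $i+Wj$, and choose a basis of $\mathcal C^\perp$ whose heaviest nonzero entries are in distinct places. Divide each entry by $\beta$ to the power of its weight, and rescale each basis element so that its heaviest entry is $1$. The results are polynomials in $\beta$. At $\beta=0$ they are at most $W^2/10$ distinct unit matrices. These are independent of the space of matrices $B_0AB_0^\top$, whose nonzero members have more than $W^2/4$ nonzero entries. So independence fails only at the roots of a nonzero polynomial of degree at most $W^4$. Since $|\F|=(w+1)^5$, we find a good $\beta$ by search.

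\paragraph{The system.}
Let $V$ be the space of vectors in $\F_q[x]^W$ of degree less than $a$. Then $V\cong\F^W$ and $\F_q[x]^W=\bigoplus_iT^iV$. The unknowns are $X$ and three additive maps $M_0,M_1,M_2$ on $V$. They define a map $M=M_0+TM_1+T^2M_2$ on $\F_q[x]^W$ that commutes with $T$. The equations state that
\begin{enumerate}
\item each $M_i$ commutes with each element of $\F_q$;
\item every coefficient, in powers of $T$, of $[x,M]$ and of each $P_lMP_l^\top$ is zero;
\item $X=B^\top M_0B'$.
\end{enumerate}
The operators $x$, $P_l$ and $P_l^\top$ have degree at most $1$ in $T$, so this is a system. The encoding above gives the first property, since preimages and lifts can be chosen $\F_2$-linearly.

\paragraph{Soundness.}
Take a $\rho$-solution. By Lemma~\ref{lem:stab}, we can make the $M_i$ linear over $\F_q$ by changes of rank $O(\rho)$. Then $M$ extends to an $\LL_0$-linear map, and $[x,M]$ and all $P_lMP_l^\top$ have $\LL_0$-rank at most some $\rho'=O(\rho)$. Choose $\gamma$ so that $8\rho'\le\alpha wa$.

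For $\lambda\in\F_q[x]$, the map $P_l[\lambda,M]P_l^\top=[\lambda,P_lMP_l^\top]$ has rank at most $2\rho'$. By (\ref{eq:confine}),
\[
\rank[\lambda,M]\le8\rho'\quad\Longrightarrow\quad\rank[\lambda,M]\le4\rho'.
\]
Hence the set of $\lambda$ with $\rank[\lambda,M]\le4\rho'$ is closed under sums and products. (Kun and Thom \cite{KT} use a similar gap for almost automorphisms of expanders.) This set contains $\F_q$ and $x$, so it is all of $\F_q[x]$. Setting $T=0$ does not increase rank. Thus $[\lambda,M_0]$ has rank $O(\rho)$ for every $\lambda\in\F$. Lemma~\ref{lem:stab} and the third equation finish the proof. \qed

\section{A Linear PCP with Exponentially Small Error}\label{sec:pcp}

\subsection{Inner Products in the Rank Metric}

Let $\omega\in\F$ have order $w$. On $\F^{\Z_w}$ define $Ye_i=\omega^ie_i$ and $Ze_i=e_{i-1}$, so that $ZY=\omega YZ$. The matrices $Y^iZ^j$, for $i,j\in\Z_w$, form a basis of $\F^{w\times w}$.

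Let $h=\lfloor w/100\rfloor=\Theta(k/\log k)$ and $h'=\lfloor h/2\rfloor$. Let $\K$ be the quotient of the polynomial ring $\F[Y]$ by an irreducible polynomial of degree $h'$. Then $|\K|=2^{\Theta(k)}$. We identify a polynomial $y$ of degree less than $h$ with the matrix $y(Y)$, and write $\bar y$ for its residue in $\K$.

\begin{lemma}\label{lem:inner}
For each $u\in\K^h$ there is a system whose unknowns are two tuples $\bX,\bG$ and a polynomial $y$ of degree less than $h$, with the following properties.
\begin{itemize}
\item Each $v\in\K^h$ gives an exact solution with $\bar y=\langle u,v\rangle$. The solution is $\F_2$-linear in $v$, and its part $\bX$ does not depend on $u$.
\item There is a function $\dec$ with values in $\K^h$, independent of $u$, such that every $\gamma k$-solution has $\bar y=\langle u,\dec(\bX)\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cA$ be the ring of formal Laurent polynomials over $\F$ in $Y,Z$ with $ZY=\omega YZ$. It lies in the division ring $\F(Y)((Z))$ of skew Laurent series. Let $\cA_m$ be the span of the $Y^iZ^j$ with $|i|,|j|\le m$. The natural map from $\cA_m$ to matrices is injective when $2m<w$.

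Partition $\Z_w$ into $O(1)$ intervals with lengths in $[h,2h)$. Call a matrix \emph{banded} in a basis if its block is zero for every pair of distinct nonadjacent intervals. The matrix $Z$ has an eigenbasis that $Y$ shifts cyclically. Elements of $\cA_h$ are banded both in this basis and in the standard one.

Represent elements of $\K$ by polynomials of degree less than $h'$, and put $R_u=\sum_{i\in[h]}Z^{-i}u_i$. The tuples $\bX$ and $\bG$ consist of matrices $X$ and $G$, each with its auxiliary unknowns from Theorem~\ref{thm:lin}. We impose the equations of that theorem, bandedness of $X$ and $G$ in both bases, and
\begin{equation}\label{eq:inner}
XR_u-y-YG+GY=0.
\end{equation}
Given $v$, take $X=\sum_iv_iZ^i$ and $y=\sum_iu_iv_i$. Then $XR_u-y=\sum_{0<|j|<h}c_j(Y)Z^j$. The element $G=\sum_j(1-\omega^j)^{-1}Y^{-1}c_jZ^j$ of $\cA_h$ solves (\ref{eq:inner}).

Now take a $\gamma k$-solution. By Theorem~\ref{thm:lin} we may replace $X$ and $G$ by $\F$-linear maps for which bandedness and (\ref{eq:inner}) hold up to $\F$-rank $O(\gamma w)$. We use an error locator, as in Berlekamp--Welch decoding and \cite{PS}. In each of the two bases, $X$ is a banded matrix plus an error of rank $O(\gamma w)$. Annihilating both errors from the left imposes $O(\gamma w^2)$ linear conditions, so some nonzero $E_1\in\cA_{h/10}$ does it. The matrix $E_1X$ has bandwidth at most $5h$ in both bases. It is therefore the matrix of some $N_1\in\cA_{5h}$. We make these choices as a function of $\bX$ alone. Similarly $E_2G=N_2$, with $0\ne E_2\in\cA_{h/10}$ and $N_2\in\cA_{5h}$.

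Next we find $E,F_1,F_2,F_3\in\cA_{10h}$, not all zero, such that
\[
E=F_1E_1,\qquad EY=F_2E_2,\qquad E=F_3E_2
\]
in $\cA$, and such that the matrix of $E$ annihilates the left side of (\ref{eq:inner}). They exist because $4(20h+1)^2-3(22h+1)^2>148h^2$, which exceeds $O(\gamma w^2)$. Since $\cA$ is a domain, $E\ne0$.

The element $F_1N_1R_u-Ey-F_2N_2+F_3N_2Y$ of $\cA_{16h}$ has zero matrix, so it is zero. Put $\tilde X=E_1^{-1}N_1$ and $\tilde G=E_2^{-1}N_2$ in $\F(Y)((Z))$. Multiplying on the left by $E^{-1}$ gives the exact identity
\[
\tilde XR_u-y=Y\tilde G-\tilde GY.
\]
The coefficient of $Z^0$ on the right is zero. Writing $\tilde X=\sum_ix_iZ^i$, we get $y=\sum_{i\in[h]}x_iu_i$.

Let $\mathcal O\subset\F(Y)$ be the ring of functions whose denominators have no irreducible factor of degree $h'$. It is invariant under $Y\mapsto\omega Y$, and the lowest $Z$-coefficient of $E_1$ is a unit in it. So all $x_i$ lie in $\mathcal O$ and have residues in $\K$. Define $\dec(\bX)=(\bar x_i)_{i\in[h]}$.
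\end{proof}

\subsection{Views and Tests}

Fix an $\F_2$-space of \emph{messages}. A \emph{view} is a named linear map from messages to $\F_2^{O(k)}$. A \emph{test} uses $O(k)$ random bits to choose a set of $O(1)$ views. A \emph{strategy} gives each view an answer, possibly $\bot$. The test \emph{accepts} if a single message produces the answers to all the chosen views. In a \emph{randomized} strategy, views with different names are answered independently. In the next two lemmas, $2^{-\gamma k}\le\eps\le1/2$.

\begin{lemma}\label{lem:open}
For messages $v\in\K^h$, there is a set of \emph{main} views and, for all $u,u'\in\K^h$, a test that always includes the views $\langle u,v\rangle$ and $\langle u',v\rangle$, with the following property. The answers to the main views determine a list of $\eps^{-O(1)}$ messages. For all $u,u'$ and all other answers, the test accepts with probability at most $\eps$, unless one message in the list produces the answers to both $\langle u,v\rangle$ and $\langle u',v\rangle$.
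\end{lemma}
\begin{proof}
Take the systems of Lemma~\ref{lem:inner} for $u$ and $u'$, with a common $\bX$. Pack $\bX$ into the diagonal blocks of one $K\times K$ matrix, where $K=O(k)$, and both tuples $\bG$ into another. Stacking the equations gives a single one,
\begin{equation}\label{eq:stack}
\sum_{j=1}^J(A_j\bX+A'_j\bG)B_j=C(y,y'),\qquad J=O(1).
\end{equation}
The main views are $\bX(v)s$ for $s\in\F_2^K$. The test chooses $s,s_0,s^*$ uniformly and puts $s_j=s_0+B_js$. It takes the products of $\bX(v)$ and of $\bG(v)$ with $s^*$, $s_j$ and $s_j+s^*$, for $0\le j\le J$. It also takes the views $y$, $y'$, $\langle u,v\rangle$ and $\langle u',v\rangle$.

Let $F(s)$ be the answer to $\bX(v)s$, and let $\Gamma$ be the graph of $F$. As long as some affine map agrees with $F$ on $\eps^C2^K$ remaining points, record it and remove those points. Here $C$ is a large constant. By Theorem~\ref{thm:pfr}, the remaining part $\Gamma_0$ has at most $\eps^42^{3K}$ additive quadruples. Two applications of Cauchy--Schwarz show that $\Gamma_0\times\Gamma\times\Gamma$ has at most $\eps2^{2K}$ triples with sum zero. Treat the answers for $\bG$ in the same way. Each pair $(s_j,s^*)$ is uniform. So, except with probability $O(\eps)$, acceptance implies that every queried product is answered by a recorded map.

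There are $\eps^{-O(1)}$ ways to assign recorded maps to the queries. Fix one. Acceptance requires additivity on each triple $s^*,s_j,s_j+s^*$. It also requires (\ref{eq:stack}) applied to $s$, where $\bX B_js$ is computed as $F(s_j)+F(s_0)$, and likewise for $\bG$. These are affine conditions on $(s,s_0,s^*)$. For a suitable $\rho=O(\log(1/\eps))$, the assignments for which they have rank above $\rho$ contribute probability at most $\eps$ in total.

Suppose that some assignment gives rank at most $\rho$. Let $\bX^*$ and $\bG^*$ be the linear parts of the maps used at $s^*$. By the additivity conditions, the linear parts used at $s_j$ are within rank $2\rho$ of these. So $(\bX^*,\bG^*,y,y')$ satisfies (\ref{eq:stack}) up to rank $O(\rho)$, and by Lemma~\ref{lem:inner} the message $\dec(\bX^*)$ produces both answers. Take the list of all $\dec(\bX^*)$ and rescale $\eps$.
\end{proof}

We now compose with the line-point test in the usual way \cite{AS,RS}.

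\begin{lemma}\label{lem:points}
Let $m\ge2$ be a constant and $D<h$. Let the messages be the polynomials $f$ on $\K^m$ of total degree at most $D$. There are tests $\cT(p,p')$, for $p,p'\in\K^m$, that include the views $f(p)$ and $f(p')$ and have the following property. Every randomized strategy has a list $L$ of $\eps^{-O(1)}$ messages such that, for uniform $p,p'$ and with probability at least $1-\eps$, either the test rejects or one member of $L$ produces the answers at both $p$ and $p'$.
\end{lemma}
\begin{proof}
Fix a parametrization of each line $\ell$. Apply Lemma~\ref{lem:open} to the coefficient vector of $f|_\ell$, with separate main views for each $\ell$. The test $\cT(p,p')$ uses the line through $p$ and $p'$, with the evaluations at these points as the two inner products. The event $p=p'$ is negligible. Fix the answers to all views other than the point views. This gives lists $L_\ell$ of size at most $\Lambda=\eps^{-O(1)}$. Except with probability $\eps$, acceptance implies that some $R\in L_\ell$ produces both answers.

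Let $\tau=\eps^C$ for a large constant $C$. Let $L$ consist of the polynomials whose expected agreement with the point answers is at least $\tau$. Any $j$ of them satisfy $j\tau\le1+j^2D/|\K|$, so $|L|\le2/\tau$.

Sample the point answers. Replace by a uniform value each answer that is $\bot$ or agrees with a member of $L$. Every polynomial now has expected agreement at most $\tau+1/|\K|$. There are $2^{k^{O(1)}}$ polynomials and $2^{\Omega(k)}$ independent answers. So by Hoeffding's inequality all agreements are at most $3\tau$, except with probability $\eps$. By Theorem~\ref{thm:ldt} and the choice of $C$, every table of line polynomials then has agreement at most $\eps/\Lambda$. Hence, except with probability $O(\eps)$, acceptance implies that the answer at $p$ is $P(p)$ for some $P\in L$.

Given $\ell$, the point $p$ is uniform on it. The probability that $R(p)=P(p)$ for some $R\in L_\ell$ and $P\in L$ with $R\ne P|_\ell$ is at most $\Lambda|L|D/|\K|\le\eps$. Otherwise $R=P|_\ell$, and $P$ produces both answers. Rescale $\eps$.
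\end{proof}

\section{A Derandomized Long Code}

We say that a set $A$ has density $\delta$ in a subspace $Q$ if $|A\cap Q|\ge\delta|Q|$.

\begin{theorem}\label{thm:code}
Let $|\Sigma|\le k^{O(1)}$, and let $\phi:\F_2^{O(k)}\to\F_2^\Sigma$ have constant degree $e$. One can construct an $\F_2$-space $U\supseteq\F_2^\Sigma$ and a multiset $\cQ$ of $2^{O(k)}$ subspaces of $U$, each of dimension $O(k)$, such that the following holds for some constants $C,\gamma,\eta>0$.

Let $t\ge1$, and let $A\subseteq U$ have density $2^{-t}$ in at least a $1-\eta$ fraction of $\cQ$. Then there is a function $G:\F_2^\Sigma\to[0,1]$ such that
\begin{itemize}
\item $\|\widehat G\|_1\le1$ and $\E G\ge2^{-Ct}$;
\item every $z$ in the image of $\phi$ with $G(z)>2^{Ct-\gamma k}$ is a sum of at most $C$ elements of $A$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $D=\lfloor\sqrt k\rfloor$. Choose a constant $m\ge2$ so that $\Sigma$ can be identified with a set of monomials of degree at most $D$ in variables $\xi_1,\dots,\xi_m$. The messages are the polynomials $f$ over $\K$ of degree at most $D$, and $U$ is the $\F_2$-dual of this space. Each message $f$ gives a character $\chi_f$ of $U$.

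For $z\in\F_2^\Sigma$, let $\langle z,f\rangle\in\K$ be the sum of the coefficients of $f$ on the support of $z$. Identify $z$ with the functional $\Tr\langle z,\cdot\rangle\in U$. Identify each view with the subspace $Q\subseteq U$ of functionals that factor through it. Its possible values are then the characters of $Q$.

\medskip\noindent\textbf{The tests.}
The \emph{first test at $p$} is $\cT(p,p')$ for $f$, with $p'$ uniform.

The second test evaluates $y_s=\langle\phi(s),f\rangle$ for a seed $s$. Let $\mu=(\xi_1\cdots\xi_m)^D$, and let $c_s$ be the sum of $\mu/\sigma$ over the monomials $\sigma$ in the support of $\phi(s)$. Then $y_s$ is the coefficient of $\mu$ in $c_sf$. Let $\Omega$ multiply $\xi_j$ by $\zeta^{(2D+1)^j}$, where $\zeta$ generates $\K^*$. Monomials with individual degrees at most $2D$ have distinct eigenvalues under $\Omega$. Let $\theta$ be the eigenvalue of $\mu$. There is thus a polynomial $g_s$, linear in $f$ and of degree at most $(m+1)D<h$, such that
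\begin{equation}\label{eq:coef}
c_sf-y_s\mu=g_s\circ\Omega-\theta g_s .
\end{equation}
The \emph{second test at $p$} chooses $s$ and $p'$ uniformly. It takes the view $y_s$ and runs $\cT(p,p')$ and $\cT(\Omega p,p')$ for $g_s$. Views for different $s$ have different names.

Pad both tests with repetitions so that they have $r$ views. Let $\cQ$ list their views over all $p$ and all random choices, giving the two tests equal weight.

\medskip\noindent\textbf{The strategy.}
Call a view $Q$ \emph{present} if $A$ has density $2^{-t}$ in it. For such $Q$, let $h_Q$ be the density function on $Q$ of the sum of two independent uniform elements of $A\cap Q$. Then $h_Q\le2^t$, $\widehat h_Q\ge0$, $\widehat h_Q(0)=1$ and $\sum\widehat h_Q\le2^t$. Answer $Q$ with $y$ with probability $2^{-t}\widehat h_Q(y)$, and with $\bot$ otherwise. Absent views get $\bot$.

We use the following identity. For functions $h_i$ on subspaces $Q_i$ and $z\in\sum_iQ_i$,
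\begin{equation}\label{eq:fourier}
\E_{z_i\in Q_i}\Big[\prod_ih_i(z_i)\ \Big|\ \sum_iz_i=z\Big]=\sum_{\chi}\chi(z)\prod_i\widehat h_i(\chi|_{Q_i}),
\end{equation}
where $\chi$ ranges over the characters of $\sum_iQ_i$. These characters correspond to the accepted tuples of answers.

For a message $P$, let $\err(p,P)$ be the probability that the answers in the second test at $p$ are produced by some $f$ with $f(p)=P(p)$ and $\langle\phi(s),f\rangle\ne\langle\phi(s),P\rangle$. We claim that
\begin{equation}\label{eq:err}
\E_p\err(p,P)\le2^{-\Omega(k)}.
\end{equation}
Fix $s$ and an answer $y\ne\langle\phi(s),P\rangle$ to the view $y_s$. Apply Lemma~\ref{lem:points} to the views for $g_s$, with error $2^{-\gamma'k}$ for a small constant $\gamma'$. Except with probability $2^{-\Omega(k)}$, the members of its list have distinct values at $p'$, and on acceptance one member $R$ gives the answers at both $p$ and $\Omega p$. By (\ref{eq:coef}), the polynomial $c_sP-y\mu-R\circ\Omega+\theta R$ then vanishes at $p$. Its coefficient of $\mu$ is nonzero. The Schwartz--Zippel lemma and a union bound over $R$ give (\ref{eq:err}).

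Let $\eps=2^{-2\gamma k}$. Let $L$ be the list of Lemma~\ref{lem:points} for the first test, with $0$ added, and let $L_4=L+L+L+L$. For small $\gamma$ and $\eta$, Markov's inequality gives a point $p$ such that:
\begin{enumerate}
\item[(a)] with probability at most $10\eps$, the first test at $p$ accepts and the answer at $p$ is outside $\{P(p):P\in L\}$;
\item[(b)] $\err(p,P)\le10\eps$ for all $P\in L_4$;
\item[(c)] the members of $L_4$ have distinct values at $p$;
\item[(d)] each test at $p$ contains an absent view with probability at most $2^{-e-2}$.
\end{enumerate}
Fix $p$, and let $Q_0$ be the view $f(p)$. Write $A_j$ for the set of sums of at most $j$ elements of $A$.

\medskip\noindent\textbf{The function $G$.}
For $z\in Q_0$, consider (\ref{eq:fourier}) for the functions $h_Q$ on the distinct views of the first test at $p$. Count it as $0$ if some view is absent. Let $\Phi(z)$ be $2^{-rt}$ times its average over the test. Then $\Phi$ vanishes outside $A_{2r}$. The coefficient $\widehat\Phi(y)$ is nonnegative and at most the probability of accepting with answer $y$ at $p$. By (d), $\widehat\Phi(0)\ge2^{-rt-1}$. On $U$ define
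\[
F=\Big(\sum_{P\in L}\widehat\Phi(P(p))\chi_P\Big)^2,\qquad G=F*F .
\]
Both functions are nonnegative. By (c), both have Fourier $\ell_1$-norm at most $1$. By (a),
\begin{equation}\label{eq:small}
F\le100\eps^2\quad\text{on }Q_0\setminus A_{2r}.
\end{equation}
Restricting $G$ to $\F_2^\Sigma$ does not increase its Fourier norm. Since $\widehat G\ge0$, its mean there is at least $\widehat G(0)\ge\widehat\Phi(0)^4\ge2^{-4rt-4}$.

\medskip\noindent\textbf{Short sums.}
Let $z=\phi(s)$, and put $J=2^{e+1}-1$. For uniform directions $d_1,\dots,d_{e+1}$, let $s_1,\dots,s_J$ be the points $s+\sum_{i\in I}d_i$ with $I\ne\emptyset$. Each $s_j$ is uniform, and $z=\sum_j\phi(s_j)$ because $\phi$ has degree $e$. Run the second test at $p$ with each of these seeds.

Let $F_z(u)=F(u)F(u+z)$. Its mean is $G(z)$, and its spectrum lies in $\{P\in L_4:\chi_P(z)=1\}$. Let $h_0$ be the convolution on $Q_0$ of $F_z|_{Q_0}$ with itself. By (c), $\widehat h_0(P(p))=\widehat F_z(P)^2$ for $P\in L_4$, and all other coefficients vanish. By (\ref{eq:small}), $h_0\le100\eps^2$ outside $A_{4r}$.

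Consider (\ref{eq:fourier}) at $z$, for $h_0$ together with the functions $h_Q$ on the distinct views of the $J$ tests. Again count it as $0$ if some view is absent, and let $\Theta$ be its average. If $z\notin A_{4r+2Jr}$, the left side shows that $\Theta\le100\eps^22^{Jrt}$.

On the right side, the trivial character contributes at least $G(z)^2/2$, by (d). A negative term comes from a message $f$ with $f(p)=P(p)$, $\chi_P(z)=1$ and $\chi_f(z)=-1$. Then $\langle\phi(s_j),f\rangle\ne\langle\phi(s_j),P\rangle$ for some $j$. By (b) and Parseval, these terms have total absolute value at most
\[
\sum_{P\in L_4}\widehat F_z(P)^2\,2^{Jrt}J\err(p,P)\le10J\eps2^{Jrt}.
\]
So $z\notin A_{4r+2Jr}$ implies $G(z)\le2^{O(t)}\sqrt\eps=2^{O(t)-\gamma k}$.
\end{proof}

The next lemma decodes dense subsets of the true Long Code. It is a counting version of the intersection lemma used by Dinur, Guruswami, Khot and Regev \cite{DGKR}. For $z\in\F_2^\Sigma$, let $\nu_z$ be the uniform distribution on triples $f_1,f_2,f_3\in\F_2^\Sigma$ with $f_1+f_2+f_3=1$ on the support of $z$.

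\begin{lemma}\label{lem:list}
Let $t\ge1$ be an integer, and let $S\subseteq\F_2^\Sigma$ have density at least $2^{-t}$. There is a random set $R\subseteq\Sigma$ with $|R|\le12t$ such that, for every $z$,
\[
\nu_z(S^3)\ge\big(2^{-24t-1}\Pr[z|_R=0]\big)^3 .
\]
\end{lemma}
\begin{proof}
We build a tree that fixes three strings one coordinate at a time. At a node, let $\delta_j$ be the density of $S$ among the extensions of the $j$-th prefix. After the next bit $b$ it becomes $\delta_j(1+(-1)^b\eps_j)$, for some $\eps_j$.

If all $|\eps_j|\le1/4$, the node has four children, one for each triple of bits with odd sum. Otherwise we \emph{mark} the coordinate, and the node has one child, in which each string takes its denser value. Every edge has weight $1/4$, and the weight of a leaf is the product along its path. Densities stay positive, so all leaves lie in $S^3$.

The weighted sum of $(\delta_1\delta_2\delta_3)^8$ over the children is at least its value at the parent. At a marked step this holds because $(5/4)^8>4$. At other steps it follows by Jensen's inequality from
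\[
\E_{b_1+b_2+b_3=1}\prod_j(1+(-1)^{b_j}\eps_j)^2=\prod_j(1+\eps_j^2)-8\eps_1\eps_2\eps_3\ge1+(|\eps_1|-|\eps_2|)^2 .
\]
So the leaves have total weight at least $2^{-24t}$. Giving the marked edges weight $1$ would produce a probability distribution. Hence the leaves with more than $12t$ marks have weight at most $4^{-12t-1}$. Let $R$ be the set of marks of a uniformly random leaf among the others.

Let $I$ be the zero set of $z$. The leaves with all marks in $I$ have weight at least $2^{-24t-1}\Pr[R\subseteq I]$. Outside $I$, each of them is a triple $(u_1,u_2,u_3)$ with sum $1$. Fix such a triple, and let $\sigma_j$ be the fraction of extensions of $u_j$ that lie in $S$. Given the whole $j$-th string, at most two children match it at each coordinate of $I$. So at most $4^{|I|}\min_j\sigma_j$ leaves extend the triple. The weight of these leaves is therefore at most
\[
\E_u\min_j\sigma_j\le\big(\E_u\sigma_1\sigma_2\sigma_3\big)^{1/3}=\nu_z(S^3)^{1/3}.\qedhere
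\]
\end{proof}

\section{Bundling Subspaces}\label{sec:bundle}

\begin{theorem}\label{thm:bundle}
Let $\cQ$ be a multiset of $2^{O(k)}$ subspaces of an $\F_2$-space $U$, each of dimension $O(k)$. One can construct a set $V$ with $2^k\le|V|\le2^{O(k)}$ and a map $\iota:V\to U$ with the following property. For all constants $\eta,\delta>0$ there is a constant $\beta\in(0,1/2)$ such that, if $I\subseteq V$ has density at least $2^{-\beta k}$, then the set of sums of $2^{80}$ elements of $\iota(I)$, with repetitions allowed, has density $2^{-\delta k}$ in at least a $1-\eta$ fraction of $\cQ$.
\end{theorem}

We need a hypergraph with polynomially many induced matchings of linear size; compare the graphs of Fischer et al.\ \cite{FLNRRS}. We build it from a squared-distance argument in the style of Behrend \cite{Beh} and the basic two-server retrieval scheme of \cite{CGKS}.

\begin{lemma}\label{lem:keys}
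There is a set $\Omega$ of size at most $k^{0.6}$, with permutations $\kappa_{j,v}$ of $\Omega$ and functions $b_{j,v}:\Omega\to\F_2$ for $j\in[80]$ and $v\in[k]$, such that the following holds. For all $\omega\in\Omega$ and $v\ne v'$, there is a $j$ with $b_{j,v'}(\kappa_{j,v}\omega)\ne b_{j,v}(\kappa_{j,v}\omega)$.
\end{lemma}
\begin{proof}
Let $B=\lfloor\sqrt{\log k}\rfloor$, $s=\lfloor\log k/(4\log\log k)\rfloor$ and $R=B\lceil\sqrt s\rceil=o(\log k)$. Let $\Omega=\Z_{R^2}^s\times(\F_2^R)^4$, which has size at most $k^{1/2+o(1)}$. We give a construction with $8$ indices $j$ for $v\in[B]^s$. Since $B^s=k^{1/8-o(1)}$, an element of $[k]$ can be encoded by ten such vectors, and we use one copy of the construction for each.

For $y\in\Z_{R^2}^s$ put $a_1(v,y)=\langle v,y\rangle$ and $a_2(v,y)=\|v\|^2+\langle v,y\rangle$, modulo $R^2$. Let $a_{i,1}$ and $a_{i,2}$ be the two base-$R$ digits of $a_i$. Write $\omega=(y,(\tau_{i,l})_{i,l\in\{1,2\}})$. The indices are $j=(i,l,e)$ with $e\in\{0,1\}$.

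The function $b_{j,v}$ returns the bit of $\tau_{i,l}$ in position $a_{i,l}(v,y)$. The permutation $\kappa_{j,v}$ replaces $y$ by $y_i$, where $y_1=y$ and $y_2=-2v-y$. If $e=1$, it also flips the bit of $\tau_{i,l}$ in position $a_{i,l}(v,y_i)$.

Suppose that $b_{j,v'}(\kappa_{j,v}\omega)=b_{j,v}(\kappa_{j,v}\omega)$ for all $j$. Adding the equations for $e=0$ and $e=1$ gives $a_{i,l}(v',y_i)=a_{i,l}(v,y_i)$. So $a_i(v',y_i)=a_i(v,y_i)$ for $i=1,2$. Adding these gives $\|v-v'\|^2\equiv0\pmod{R^2}$. Since $\|v-v'\|^2<R^2$, we have $v=v'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Choose a field $\mathbb H$ of characteristic $2$ with $|\mathbb H|^{|\Omega|}=2^{\Theta(k)}$, large enough that each $Q\in\cQ$ has an $\F_2$-linear surjection $\pi_Q:\mathbb H^\Omega\to Q$. As in \cite{AFWZ}, place on $\cQ$ a constant-degree expander whose nontrivial normalized eigenvalues have absolute value at most $1/2$.

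An element of $V$ is a walk $(Q_v)_{v\in[k]}$ together with a tuple $u=(u_j)_{j\in[80]}$ of vectors in $\mathbb H^{\Omega\times\F_2}$. Its image under $\iota$ is $\sum_v\pi_{Q_v}(\sigma_v(u))$, where
\[
\sigma_v(u)_\omega=\prod_{j\in[80]}u_j\big[\kappa_{j,v}\omega,\ b_{j,v}(\kappa_{j,v}\omega)\big].
\]
For a fixed walk, $\iota$ is additive in each $u_j$.

Let $S_{j,v}$ be the space of vectors supported on the graph of $b_{j,v}$, and choose $u'$ uniformly from $\prod_jS_{j,v}$. By Lemma~\ref{lem:keys}, $\sigma_{v'}(u')=0$ for all $v'\ne v$. The coordinates of $\sigma_v(u')$ are independent, and each is a product of $80$ independent uniform elements of $\mathbb H$. So $\iota(u')$ lies in $Q_v$ and takes each value with probability at most $80^{|\Omega|}/|Q_v|$.

Let $\tau=2^{-\beta k-1}$. Call a walk \emph{dense} if $I$ contains at least a $\tau$ fraction of its tuples. At least a $\tau$ fraction of the walks are dense. Fix a dense walk and $v\in[k]$. Choose $u$ uniformly and $u'$ as above, and consider the $2^{80}$ tuples $(u_j+e_ju'_j)_j$ with $e\in\{0,1\}^{80}$. Applying Cauchy--Schwarz once for each $j$ shows that they all lie in $I$ with probability at least $\tau^{2^{80}}$. Their images sum to $\iota(u')$. So the set of sums has density $\tau^{2^{80}}80^{-|\Omega|}$ in $Q_v$, which is at least $2^{-\delta k}$ for small $\beta$.

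Finally, a random walk avoids a given $\eta$ fraction of $\cQ$ with probability at most $(1-\eta/2)^k$. This is less than $\tau$ for small $\beta$. So the dense walks visit at least a $1-\eta$ fraction of $\cQ$.
\end{proof}

\section{Hypergraph Coloring Hardness}

We now prove Theorem~\ref{thm:main}. Take the constraint system of Theorem~\ref{thm:pcp}, with alphabet $\Sigma$, and let $k=\lceil\log n\rceil$. A \emph{block} is a variable or a constraint. For a variable $v$ put $\Sigma_v=\Sigma$. For a constraint $u$, let $\Sigma_u\subseteq\Sigma^c$ be its set of satisfying tuples.

A constraint $u$ on variables $v_1,\dots,v_c$ has the following Long Code test.
\begin{enumerate}
\item Choose $z_{v_1},\dots,z_{v_c}\in\F_2^\Sigma$ uniformly. For $\sigma\in\Sigma_u$, put $z_u(\sigma)=\prod_i(1+z_{v_i}(\sigma_i))$.
\item For each $B\in\{u,v_1,\dots,v_c\}$, choose $f_{B,1},f_{B,2},g_B\in\F_2^{\Sigma_B}$ uniformly, and put $f_{B,3}=f_{B,1}+f_{B,2}+1+(1+z_B)g_B$.
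\end{enumerate}
Given the first step, the triples $(f_{B,j})_j$ are independent, with laws $\nu_{z_B}$. The functions $f_{B,j}$ are polynomials of degree at most $c+1$ in $k^{O(1)}$ random bits. We lay these bits out in the same way for all constraints, and draw them from the generator of Lemma~\ref{lem:prg}.

Over all constraints and seeds, the functions given to a block $B$ lie in the images of $O(1)$ maps of constant degree. Using selector bits, combine these into one map $\phi_B$. Apply Theorem~\ref{thm:code} to each $\phi_B$, with common parameters. This gives spaces $U_B$, multisets $\cQ_B$ of equal size, and constants $C,\gamma,\eta$, where we take $C$ to be an integer. Let $U=\bigoplus_BU_B$. Let $\cQ$ contain one copy of $\cQ_B$ for each constraint $u$ and each $B\in\{u,v_1,\dots,v_c\}$.

\begin{description}
\item[Vertices.] The vertex set is the set $V$ given by Theorem~\ref{thm:bundle} for $\cQ$, with its map $\iota:V\to U$.
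\item[Edges.] Let $r=3(c+1)C\cdot2^{80}$. A set of $r$ vertices is an edge if, for some constraint and some seed, each of the $3(c+1)$ functions $f_{B,j}$ is the sum of the images of an even number of these vertices.
\end{description}

The hypergraph $H$ has $N=2^{O(k)}=n^{O(1)}$ vertices and can be constructed in polynomial time.

\subsection{Completeness}

A satisfying assignment gives each block a label $\sigma_B\in\Sigma_B$. Choose a linear functional on $U$ that equals evaluation at $\sigma_B$ on each $\F_2^{\Sigma_B}$. Color each vertex by the value of this functional on its image.

If an edge were monochromatic, all its functions would satisfy $f_{B,j}(\sigma_B)=0$. But by the definition of $z_u$, some block of the constraint has $z_B(\sigma_B)=1$. In that block the three values sum to $1$. So $H$ is $2$-colorable.

\subsection{Soundness}

Suppose that the \textsc{3-Sat} instance is unsatisfiable. Let $\delta>0$ be a small constant, and put $t=\lceil\delta k\rceil$ and $t'=Ct+1$. Let $\beta$ be given by Theorem~\ref{thm:bundle} for $\eta/(2c+2)$ and $\delta$. We show that every $I\subseteq V$ of density at least $2^{-\beta k}$ contains an edge.

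Let $A$ be the set of sums of $2^{80}$ elements of $\iota(I)$. Call a block $B$ \emph{good} if $A$ has density $2^{-t}$ in at least a $1-\eta$ fraction of $\cQ_B$. For at least half of the constraints, all $c+1$ blocks are good. For a good block, Theorem~\ref{thm:code} gives a function $G_B$. The set $S_B=\{G_B\ge2^{-t'}\}$ has density at least $2^{-t'}$. Let $R_B$ be its random list from Lemma~\ref{lem:list}, chosen independently for different blocks.

Assign to each good variable a uniform element of its list, if the list is nonempty, and assign the other variables arbitrarily. If $\prod_iR_{v_i}$ contains a satisfying tuple of $u$, then $u$ is satisfied with probability at least $(12t')^{-c}=\Omega((\log n)^{-c})$. No assignment satisfies more than a $(\log n)^{-c-1}$ fraction of the constraints. So there is a constraint $u$, with all blocks good, such that with probability at least $1/2$ the product $\prod_iR_{v_i}$ contains no satisfying tuple.

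Fix this $u$, and lists for which this happens. With probability at least $2^{-24ct'}$, every $z_{v_i}$ is $0$ on $R_{v_i}$ and $1$ on $\{\sigma_i:\sigma\in R_u\}\setminus R_{v_i}$. Each $\sigma\in R_u$ has some $\sigma_i\notin R_{v_i}$, so $z_u$ then vanishes on $R_u$. Hence
\[
\E_z\prod_B\Pr[z_B|_{R_B}=0]\ge2^{-24ct'-1}.
\]
By Lemma~\ref{lem:list} and Jensen's inequality, the truly random test has all $f_{B,j}\in S_B$ with probability at least $2^{-O(t)}$. Therefore
\[
\E\prod_{B,j}G_B(f_{B,j})\ge2^{-C't},
\]
where the constant $C'$ does not depend on $\delta$.

Expand each $G_B$ in characters. The product becomes a combination of functions $(-1)^P$, where $P$ has degree at most $c+1$ in the random bits. The coefficients have total absolute value at most $1$. So passing to the generator changes the expectation by at most $2^{-\Omega(k)}$. For small $\delta$, some seed thus has
\[
G_B(f_{B,j})\ge2^{-C't-1}>2^{Ct-\gamma k}\qquad\text{for all }B,j.
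\]
By Theorem~\ref{thm:code}, each $f_{B,j}$ is a sum of at most $C$ elements of $A$. After cancelling repeated vertices in pairs, it is the sum of the images of an even number of vertices of $I$. At most $r$ vertices are used in total. Adding further vertices of $I$ gives an edge inside $I$.

We conclude that $\alpha(H)<2^{-\beta k}\le N^{-\eps}$ for a constant $\eps>0$. This proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use a randomized product \cite{BS}. Fix an integer $j>2/(\eps\gamma)$, and sample $M=\lceil N^{\eps j}\rceil$ tuples from $V^j$ independently. A set of $r$ samples is an edge if, in some coordinate, their entries are the $r$ vertices of an edge of $H$. If $H$ is $2$-colorable, the new hypergraph is $2^j$-colorable.

Suppose that $\alpha(H)<N^{-\eps}$. Every independent set of samples lies in a product of $j$ independent sets of $H$. There are at most $2^{jN}$ such products. Each contains $jN$ or more samples with probability at most $2^{jN}/(jN)!$. So with high probability all independent sets have size less than $jN\le M^\gamma$.
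\end{proof}

\end{document}
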